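\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Sch}{\mathcal{S}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}

\begin{document}

\title[Vacuum spacetimes not covered by CMC time]
{Vacuum cosmological spacetimes not covered by their constant mean curvature foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the region covered by the constant mean curvature (CMC) foliation of a spatially compact, maximal globally hyperbolic solution of the Einstein vacuum equations. On every closed $3$-manifold without metrics of positive scalar curvature we find a nonempty open set of initial data whose developments contain CMC Cauchy hypersurfaces but are not covered by them. This confirms a prediction of Rendall, and answers the question whether the conclusion of the dust example of Isenberg and Rendall can hold in vacuum. The future boundary of the covered region is a smooth spacelike CMC hypersurface without compact components. In a small mass limit of our examples it converges to the cylinder $r=3m/2$ of the Schwarzschild black hole. No symmetry and no assumption on the long time evolution is used.
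\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{cosmological spacetime} is a connected globally hyperbolic Lorentzian manifold $(M,\g)$ with compact Cauchy hypersurfaces such that $\Ric(\xi,\xi)\geq0$ for all timelike $\xi$. The basic examples are the maximal globally hyperbolic developments of \emph{vacuum data} on a closed connected $3$-manifold $X$, that is, of smooth solutions $(g,K)$ of the constraint equations
\begin{equation}\label{eq:constraints}
\Scal_g-|K|^2+(\operatorname{tr}K)^2=0,\qquad \operatorname{div}K=d(\operatorname{tr}K).
\end{equation}
We measure the mean curvature $H=\operatorname{tr}K$ with the sign that makes it positive on expanding hypersurfaces.

Suppose that $M$ has a Cauchy hypersurface of positive constant mean curvature (CMC) and no maximal one. The second condition follows from the first in vacuum when $X$ carries no metric of positive scalar curvature, for instance when $X$ has an aspherical prime summand \cite{GL}. The mean curvatures of the CMC Cauchy hypersurfaces then fill an open interval $I\subset(0,\infty)$. Each $h\in I$ is realized by exactly one of them, $S_h$, and these leaves foliate an open subset of $M$, see \cite{BF,MT,Ge,Ba3}. The mean curvature is therefore a canonical time coordinate, and one wants to know whether it is defined on the whole spacetime.

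This is the case for Gowdy spacetimes on the torus \cite{IM}, for vacuum spacetimes in dimension $2+1$ \cite{AMT}, and in the expanding direction for small perturbations of compact quotients of the Milne model \cite{AM}. Isenberg and Rendall \cite{IR} constructed maximal developments of the Einstein--dust equations with a CMC foliation that does not cover them. Their argument is based on collisions of dust shells. Andersson's survey \cite{An} lists the existence of similar examples in vacuum as an open question. Vacuum spacetimes with no CMC Cauchy hypersurface at all were later found by Chru\'sciel, Isenberg and Pollack \cite{CIP}, following Bartnik \cite{Ba3}, but these say nothing about the extent of a foliation that does exist.

Rendall \cite[Section 1]{Re} predicted that covering fails when black holes form in an expanding universe. His model is the Schwarzschild spacetime of mass $m$, in which the maximal slicing stops at the cylinder $r=3m/2$, see \cite{EW,Rh,ES}. He also suggested that the covered region is then bounded by a smooth noncompact maximal hypersurface resembling this cylinder. The difficulty in proving this is that the cylinder is a barrier of infinite extent. To find it in a closed universe one would have to control a black hole for all time, whereas Cauchy stability only controls compact sets, and a leaf may go around the edge of a compact piece of the cylinder.

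Our main result, Theorem \ref{thm:main}, shows that covering fails on an open set of vacuum data. Theorems \ref{thm:boundary} and \ref{thm:limit} describe where the foliation stops.\\

The following notation is used throughout:
\begin{itemize}
\item Cauchy hypersurfaces are smooth and spacelike, $\nu$ is the future unit normal, $D$ is the connection of $\g=\langle\cdot,\cdot\rangle$, and $K(Y,Y')=\langle D_Y\nu,Y'\rangle$;
\item \emph{development} means maximal globally hyperbolic vacuum development;
\item $|\xi|=\sqrt{-\langle\xi,\xi\rangle}$ for causal $\xi$, and $d(A,A')$ is the supremum of the lengths of the future causal curves from $A$ to $A'$;
\item $H_*:=\inf I$, and $B$ is the boundary of the union of the chronological pasts of the leaves $S_h$, so that $B=\emptyset$ exactly when the foliation covers the future of its leaves;
\item $\Sch$ is the Kruskal extension of the Schwarzschild spacetime of mass $1$, and $r$ is its area radius;
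\item $E_T\subset\Sch$, $T\geq0$, is the spherically symmetric maximal Cauchy hypersurface asymptotic to Killing time $T$ at both ends (see Section \ref{sec:prelim}).
\end{itemize}

\begin{theorem}\label{thm:main}
Let $X$ be a closed connected $3$-manifold with no metric of positive scalar curvature. There is a nonempty set $\mathcal U$ of vacuum data on $X$, open in the $C^\infty$ topology among all vacuum data, such that the development $M$ of every element of $\mathcal U$ has the following properties.
\begin{itemize}
\item[i)] $M$ contains a Cauchy hypersurface of constant mean curvature $3$.
\item[ii)] There is a nonempty open subset of $M$ which meets no CMC Cauchy hypersurface, and no Cauchy hypersurface with $H\geq0$.
\item[iii)] There is $c>0$ such that every leaf $S_h$ with $h\leq3$ contains a point where the Kretschmann scalar $\langle\Rm,\Rm\rangle$ is at least $c$.
\end{itemize}
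\end{theorem}

The assumption on $X$ is expected to be necessary. Indeed, the CMC global existence conjecture asserts that on the remaining manifolds the mean curvature takes all real values, and this implies covering \cite[Conjectures 1 and 2]{Re}.

Part iii) concerns the study of the long time behaviour of the Einstein flow begun by Anderson \cite{And}, which assumes a scale invariant curvature bound. Following \cite{Lo}, call the flow \emph{type III} if $H_*=0$ and $\sup_{S_h}|\Rm|=O(h^2)$ as $h\to0$, the norm being taken in an orthonormal frame adapted to $S_h$. Since $|\langle\Rm,\Rm\rangle|\leq|\Rm|^2$, we get at once the following.

\begin{corollary}
For $X$ as above, the expanding CMC vacuum data which generate a type III flow are not dense among the expanding CMC vacuum data on $X$.
\end{corollary}

The next statement holds in any dimension. It is a consequence of Bartnik's interior gradient estimate \cite{Ba2}.

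\begin{theorem}\label{thm:boundary}
Let $M$ be a cosmological spacetime with a Cauchy hypersurface of positive constant mean curvature and no maximal Cauchy hypersurface. If $B\neq\emptyset$, then $B$ is a smooth spacelike hypersurface of constant mean curvature $H_*$, none of its components is compact, and $S_h\to B$ smoothly on compact sets as $h\downarrow H_*$.
\end{theorem}

Finally, we locate $B$ in our examples.

\begin{theorem}\label{thm:limit}
Let $X$ be as in Theorem \ref{thm:main}. There are vacuum data $(g_m,g_m)$ on $X$, defined for small $m>0$, whose rescaled developments $(M_m,m^{-2}\g_m)$ converge smoothly to $\Sch$ on compact subsets of $\Sch$ as $m\to0$, in such a way that:
\begin{itemize}
\item[i)] for every $T>0$, the leaf $S_{3-3mT}$ exists for small $m$ and converges smoothly on compact sets to $E_T$;
\item[ii)] the boundary $B$ converges smoothly on compact sets to the cylinder $\{r=3/2\}$ in the black hole region.
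\end{itemize}
\end{theorem}

We do not decide whether $H_*=0$ in these spacetimes; this is an instance of the global existence conjecture, and none of our results depends on it. If it holds, then $B$ is maximal, as Rendall suggested. We also prove nothing about the ends of $B$ for fixed $m$.

The main point in the proof of Theorem \ref{thm:main} is to replace the cylinder by the level sets of the Lorentzian distance from one trapped sphere. These are again noncompact, but their mean curvature, multiplied by the distance, extends smoothly to the null normals of the sphere. Its negativity can thus be checked on a compact set of normal vectors and is stable under perturbation. Beyond that set only the sign of the Ricci curvature is needed. The data are obtained by a connected sum of the kind studied by Joyce \cite{Jo} and by Isenberg, Mazzeo and Pollack \cite{IMP}; Burkhart and Pollack \cite{BP} used such necks to prove geodesic incompleteness. We give a short direct construction of the special case that we need.

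Section \ref{sec:prelim} recalls known facts on CMC hypersurfaces and on the Schwarzschild spacetime. The barrier is constructed in Section \ref{sec:barrier}. Section \ref{sec:gradient} presents Bartnik's estimate and the proof of Theorem \ref{thm:boundary}. Theorems \ref{thm:main} and \ref{thm:limit} are proved in Sections \ref{sec:data} and \ref{sec:limit}.

\section{Preliminaries on CMC hypersurfaces and on the Schwarzschild spacetime}\label{sec:prelim}

We begin with two classical comparison principles, see \cite{BF,Ba3}.

\begin{lemma}\label{lem:compare}
Let $P$ and $S$ be spacelike hypersurfaces without boundary.
\begin{itemize}
\item[i)] If $P$ touches $S$ from the past at a point, then $H_P\leq H_S$ at that point.
\item[ii)] Suppose that a future timelike geodesic $\gamma$ from $p\in P$ to $q\in S$ has length $d(P,S)>0$ and that $\Ric(\dot\gamma,\dot\gamma)\geq0$. Then $H_S(q)\leq H_P(p)$.
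\end{itemize}
\end{lemma}

For ii), one sums the second variation of length over a parallel orthonormal frame normal to $\gamma$, and obtains $\int\Ric(\dot\gamma,\dot\gamma)+H_S(q)-H_P(p)\leq0$.

\begin{proposition}[\cite{MT,Ge,Ba1,Ba3}]\label{prop:cmc}
Let $M$ be a cosmological spacetime.
\begin{itemize}
\item[i)] If $S'$ and $S''$ are Cauchy hypersurfaces, $S''$ lies in the chronological future of $S'$, and $H_{S'}>h>H_{S''}$ for a constant $h$, then there is a Cauchy hypersurface with $H\equiv h$ between them.
\item[ii)] Suppose that $M$ has a CMC Cauchy hypersurface with $H>0$ and no maximal Cauchy hypersurface. Then all its CMC Cauchy hypersurfaces are the leaves $S_h$ of a smooth foliation of an open set, $h$ ranges over an open interval $I\subset(0,\infty)$, and $S_h$ moves to the future as $h$ decreases.
\end{itemize}
\end{proposition}

\begin{lemma}\label{lem:nomax}
Let $X$ be as in Theorem \ref{thm:main}. A development of vacuum data on $X$ that contains a Cauchy hypersurface with $H>0$ contains no maximal Cauchy hypersurface.
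\end{lemma}

\begin{proof}
On a maximal Cauchy hypersurface, $\Scal_g=|K|^2\geq0$. As $X$ has no metric of positive scalar curvature, $g$ is Ricci flat \cite[Chapter 4]{Be}, and so $K=0$. The development is then $(\R\times X,-dt^2+g)$. By Lemma \ref{lem:compare}-i), each of its Cauchy hypersurfaces has $H\leq0$ at a maximum point of $t$.
\end{proof}

The only fact about the evolution problem that we use, apart from existence and uniqueness of developments, is Cauchy stability, see \cite[Section 7.6]{HE} and \cite[Chapter 15]{Ri}.

\begin{proposition}\label{prop:stability}
Let $(M,\g)$ be the development of vacuum data $(\Sigma,g,K)$, and let $O\subset M$ be open and relatively compact. Let $(\Sigma_j,g_j,K_j)$ be vacuum data with developments $(M_j,\g_j)$. Suppose that an exhausting sequence of open subsets of $\Sigma$ is identified with open subsets of the $\Sigma_j$, and that $(g_j,K_j)\to(g,K)$ in $C^\infty_{\rm loc}(\Sigma)$. Then for large $j$ there are time orientation preserving embeddings $O\to M_j$, extending these identifications, along which the pullbacks of $\g_j$ converge smoothly to $\g$.
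\end{proposition}

The spacetime $\Sch$ is the development of
\begin{equation}\label{eq:schdata}
\Sigma=\R^3\setminus\{0\},\qquad g=\Big(1+\frac1{2|z|}\Big)^4|dz|^2,\qquad K=0 .
\end{equation}
In its black hole region the metric is
\[
-\Big(\frac2r-1\Big)^{-1}dr^2+\Big(\frac2r-1\Big)d\bar t^{\,2}+r^2g_{S^2},\qquad 0<r<2,\quad \bar t\in\R,
\]
and $r$ decreases to the future. The cylinders of constant $r$ in this region have mean curvature
\begin{equation}\label{eq:cyl}
\frac{2r-3}{r^{3/2}\sqrt{2-r}} .
\end{equation}
The normal exponential map of $\Sigma$ defines global Gaussian coordinates $(t,z)$ on $\Sch$, the Novikov coordinates \cite[\S31.4]{MTW}. Along each future normal geodesic $r$ decreases to $0$. Hence, for $0<c<2$, the cylinder $\{r=c\}$ in the black hole is the graph of a smooth function $t_c:\Sigma\to(0,\infty)$, which tends to infinity at both ends of $\Sigma$.

The region $\{0\leq t<t_{3/2}\}$ is foliated by spherically symmetric maximal Cauchy hypersurfaces $E_T$, $T\geq0$, with $E_0=\Sigma$. On $E_T$ the Killing time, oriented to the future in each exterior region, tends to $T$ at both ends \cite{EW,Rh,BO}. Thus $E_T$ is the graph of a function $e_T$, and $e_T$ increases from $0$ to $t_{3/2}$ with $T$. For bounded $t$ the Killing time equals $t+O(1/r)$, so $e_T\to T$ at both ends of $\Sigma$.

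\begin{lemma}\label{lem:kruskal}
Let $u:\Sigma\to\R$ be a smooth function with spacelike maximal graph and $0\leq u\leq t_{3/2}$. If $0\leq T_1\leq\liminf u$ and $\limsup u\leq T_2<\infty$ at both ends, then $e_{T_1}\leq u\leq e_{T_2}$.
\end{lemma}

\begin{proof}
The graph of $t_{3/2}$ is maximal by \eqref{eq:cyl}. Since $u$ is bounded, the strong maximum principle gives $u<t_{3/2}$. Hence $u(z)=e_{\theta(z)}(z)$ for a continuous function $\theta\geq0$, and $\limsup\theta\leq T_2$ at the ends. If $T:=\sup\theta>T_2$, the supremum is attained, and $u$ touches $e_T$ from below. Then $u\equiv e_T$, which contradicts the behaviour at the ends. The lower bound is proved in the same way.
\end{proof}

\section{A compact barrier for expanding Cauchy hypersurfaces}\label{sec:barrier}

Let $\Gamma$ be a closed spacelike submanifold of codimension two in a spacetime. Let $N\Gamma$ be its normal bundle and $N^+\Gamma$ the set of nonzero future causal normal vectors. We give $N\Gamma$ the density $dA\,d\xi$, where $dA$ is the area element of $\Gamma$ and $d\xi$ that of the Lorentzian normal planes. We denote by $J$ the absolute value of the Jacobian of the normal exponential map. Where $J>0$ we set
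\[
\Theta(\xi):=1+\frac{d}{d\lambda}\Big|_{\lambda=1}\log J(\lambda\xi).
\]
This function is smooth on $\{J>0\}$, also at null vectors.

Let $\xi\in N^+\Gamma$ be timelike with $J(\xi)>0$, and let $P_\xi$ be the image under $\exp$ of a small neighbourhood of $\xi$ in $\{\eta\in N^+\Gamma:|\eta|=|\xi|\}$. By the Gauss lemma, $P_\xi$ is a spacelike hypersurface orthogonal to the geodesics from $\Gamma$. In polar coordinates on the normal planes, with radius $s$ and rapidity $\beta$, the spacetime volume element is $sJ\,ds\,d\beta\,dA$. Taking the divergence of $\partial_s$ we find
\begin{equation}\label{eq:HP}
H_{P_\xi}(\exp\xi)=\partial_s\log(sJ)=\frac{\Theta(\xi)}{|\xi|}.
\end{equation}

\begin{definition}\label{def:screened}
A point $p$ is \emph{screened} if there are $\Gamma$ as above and a compact set $Z\subset N^+\Gamma$, contained in the domain of $\exp$, such that
\begin{itemize}
\item[a)] $Z$ meets every ray $\{\lambda\xi:\lambda>0\}$ with $\xi\in N^+\Gamma$;
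\item[b)] $J>0$ and $\Theta<0$ on $Z$;
\item[c)] $d(\Gamma,p)>\max_{\xi\in Z}|\xi|$.
\end{itemize}
\end{definition}

The screened points form an open set, which contains the causal future of each of its points.

\begin{theorem}\label{thm:barrier}
In a cosmological spacetime, every screened point lies in the chronological future of every Cauchy hypersurface with $H\geq0$.
\end{theorem}

\begin{proof}
Otherwise some Cauchy hypersurface $S$ with $H\geq0$ contains a screened point. Let $\Gamma$ and $Z$ be as in Definition \ref{def:screened}, so that $d:=d(\Gamma,S)>\max_Z|\xi|$. By compactness and global hyperbolicity, $d$ is the length of a geodesic $\gamma(s)=\exp(s\xi)$, $0\leq s\leq d$, from $\Gamma$ to $S$, with $\xi\in N^+\Gamma$ and $|\xi|=1$. By a) there is $s_0\in(0,d)$ with $s_0\xi\in Z$.

Every point of $P:=P_{s_0\xi}$ is reached from $\Gamma$ by a geodesic of length $s_0$. Hence $d(P,S)\leq d-s_0$, and $\gamma|_{[s_0,d]}$ realizes $d(P,S)$. Lemma \ref{lem:compare}-ii), \eqref{eq:HP} and b) give
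\[
H_S(\gamma(d))\leq H_P(\gamma(s_0))=\frac{\Theta(s_0\xi)}{s_0}<0,
\]
which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $Q$ be a compact set of screened points of $(M,\g)$. There is a relatively compact open set $O\supset Q$ with the following property. Suppose that $O$ is embedded in spacetimes $(M_j,\g_j)$, preserving time orientation, and that $\g_j\to\g$ smoothly on $O$. Then all points of $Q$ are screened in $M_j$ for large $j$.
\end{lemma}

\begin{proof}
It suffices to treat a neighbourhood of one point $p\in Q$. Take $\Gamma$ and $Z$ as in Definition \ref{def:screened} and a timelike curve from $\Gamma$ to $p$ longer than $\max_Z|\xi|$. Let $O$ contain this curve and the compact set $\{\exp(\lambda\xi):\xi\in Z,\ 0\leq\lambda\leq1\}$.

Projecting onto the $\g_j$-normal bundle $N_j\Gamma$ and orthonormalizing, we obtain bundle isometries $A_j:N\Gamma\to N_j\Gamma$ which converge smoothly to the identity. The set $Z_j:=A_jZ$ satisfies a), and the maximum in c) is the same for $Z_j$ as for $Z$. Geodesics depend smoothly on the metric and on their initial data, so $J_j\circ A_j\to J$ in $C^1$ near $Z$. This gives b) for large $j$. Finally, for large $j$ the chosen curve, and all curves in a fixed small $C^1$ neighbourhood of it, are timelike for $\g_j$ and longer than $\max_Z|\xi|$. This gives c) near $p$.
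\end{proof}

\begin{proposition}\label{prop:sch}
Every point of the black hole region of $\Sch$ with $r<1/2$ is screened.
\end{proposition}

\begin{proof}
Given such a point $p$, let
\[
\Gamma:=\{r=1,\ \bar t=\bar t(p)\},\qquad Z:=\{\xi\in N^+\Gamma:\ r(\exp\xi)=1/2\}.
\]
The future causal normal geodesics of $\Gamma$ are radial, and along each of them $r$ decreases to $0$ with nonzero derivative. Thus $Z$ is compact and meets every ray once.

Consider a timelike normal geodesic, parametrized by arclength $s$, and put $q:=-\dot r>0$. There is a constant $E$ such that
\[
q^2=E^2-1+\frac2r,\qquad\text{whence}\qquad \dot q=\frac1{r^2},\quad \ddot q=\frac{2}{r^3}\,q .
\]
The Jacobi field obtained by varying the rapidity has length $j$, where $\ddot j=2j/r^3$, $j(0)=0$ and $\dot j(0)=1$. Since $q$ is an increasing solution of the same equation,
\[
j(s)=q(0)\,q(s)\int_0^sq^{-2},\qquad \frac{\dot j}{j}=\frac{\dot q}{q}+\Big(q(s)^2\int_0^sq^{-2}\Big)^{-1}\leq\frac1{r^2q}+\frac1s .
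\]
By spherical symmetry $sJ=r^2j$, and $j\geq s$ by convexity. At the point where $r=1/2$ we have $q^2\geq3$ and $sq\geq\int_0^sq=1/2$. Therefore $J\geq1/4$ there, and
\[
\Theta=s\Big(\frac{\dot j}{j}-\frac{2q}{r}\Big)\leq1+sq\Big(\frac4{q^2}-4\Big)\leq1-\frac12\cdot\frac83=-\frac13 .
\]
Both bounds are independent of $E$, so by continuity they hold at the null vectors of $Z$ as well. This proves b). For c), following the curve from $\Gamma$ to $p$ along which only $r$ varies, we get
\[
\max_Z|\xi|=\int_{1/2}^1\frac{dr}{\sqrt{2/r-1}}<\int_{r(p)}^1\frac{dr}{\sqrt{2/r-1}}\leq d(\Gamma,p).\qedhere
\]
\end{proof}

\section{Bartnik's gradient estimate and the boundary of the covered region}\label{sec:gradient}

The following is a special case of \cite[Theorem 3.1]{Ba2}. We include the proof because we shall apply it to a sequence of metrics. The spacetime has dimension $n+1\geq3$.

\begin{theorem}[Bartnik \cite{Ba2}]\label{thm:gradient}
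Let $\tau$ be a smooth function with timelike gradient on a spacetime, let $\T$ be the future unit vector field parallel to this gradient, let $Q$ be compact and $L>0$. There is $k>0$ with the following property. If $S$ is a spacelike hypersurface without boundary, of constant mean curvature $|H|\leq L$, and $S\cap\{\tau\geq0\}$ is a compact subset of $Q$, then the tilt $w:=-\langle\nu,\T\rangle$ satisfies
\[
w\,\tau^k\leq2\,(\max_Q\tau)^k\qquad\text{on }S\cap\{\tau\geq0\}.
\]
The same $k$ works for all metrics sufficiently $C^\infty$ close to the given one near $Q$.
\end{theorem}

\begin{proof}
The constants $C,c>0$ below depend only on $n$, $L$, a positive lower bound for the length of the gradient of $\tau$ on $Q$, and bounds on $Q$ for $\tau$, $D^2\tau$, $D\T$, $D^2\T$ and $\Ric$, measured in the Riemannian metric $\g+2\T^\flat\otimes\T^\flat$. In this metric $\nu$ and the vectors $e_i$ of an orthonormal frame of $S$ have norm at most $\sqrt2\,w$. The tangential part $\T^\top$ of $\T$ has $\g$-length $\sqrt{w^2-1}$. Differentiating on $S$, with summation over repeated indices, we get
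\begin{align*}
\nabla_iw&=-K(e_i,\T^\top)-\langle\nu,D_{e_i}\T\rangle,\\
\Delta w&=|K|^2w-(\operatorname{div}K)(\T^\top)-2K_{ij}\langle e_j,D_{e_i}\T\rangle-\langle\nu,D^2_{e_i,e_i}\T\rangle-H\langle\nu,D_\nu\T\rangle .
\end{align*}
Since $H$ is constant, the Codazzi equation gives $|(\operatorname{div}K)(\T^\top)|=|\Ric(\nu,\T^\top)|\leq Cw^3$. If $\lambda$ is an eigenvalue of $K$ of largest modulus, it follows that
\[
\Delta w\geq|K|^2w-C|K|w^2-Cw^3,\qquad|\nabla w|\leq|\lambda|w+Cw^2 .
\]
Moreover $|K|^2\geq\lambda^2+\frac{(H-\lambda)^2}{n-1}\geq(1+\frac1n)\lambda^2-H^2$. By Young's inequality, with $\gamma=\frac1{2n}$,
\begin{equation}\label{eq:logw}
\Delta\log w\geq\gamma|\nabla\log w|^2-Cw^2 .
\end{equation}
This is the curved form of the almost superharmonicity of the small power $w^{-\gamma}$ used in \cite{BS,BI}. We also have $\Delta\tau\geq-Cw^2$ and $|\nabla\tau|^2\geq c(w^2-1)$.

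At a positive maximum of $w\tau^k$ on $S\cap\{\tau\geq0\}$ we have $\nabla\log w=-k\nabla\tau/\tau$, so \eqref{eq:logw} yields
\[
0\geq\Delta(\log w+k\log\tau)\geq(\gamma k^2-k)\frac{|\nabla\tau|^2}{\tau^2}-C\Big(1+\frac k\tau\Big)w^2 .
\]
If $w\geq2$ at this point, then $\gamma k^2-k\leq C(1+k)$. We choose $k$ so large that this is false, and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
By \cite{BeS} we may write $M=\R\times X$ and $\g=-N^2dt^2+g_t$, with $X$ closed and connected. Each leaf $S_h$ is the graph of a smooth function $u_h$ on $X$, which increases as $h$ decreases. Fix $h_0\in I$, assume $u_{h_0}\geq0$ after a translation of $t$, and consider $h\leq h_0$. Set $u:=\sup_hu_h$, with values in $[0,\infty]$.

As the graphs are spacelike, for every $A>0$ the functions $\min\{u_h,A\}$ are uniformly Lipschitz. Hence $u$ is continuous, $\Omega:=\{u<\infty\}$ is open, and $B=\partial\{t<u\}$ is the graph of $u$ over $\Omega$.

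We apply Theorem \ref{thm:gradient} with $\tau=A+1-t$ and $Q=[0,A+1]\times X$. It shows that the tilt of $S_h$ is bounded on $\{t\leq A\}$, independently of $h$. Consequently, on compact subsets of $\Omega$ the functions $u_h$ are bounded in $C^1$ and the mean curvature equation is uniformly elliptic along them. Interior $C^{1,\alpha}$ and Schauder estimates \cite[Chapters 13 and 6]{GT} give $u_h\to u$ in $C^\infty_{\rm loc}(\Omega)$. So $B$ is smooth and spacelike, with mean curvature $H_*$.

If a component of $B$ were compact, its projection would be open and closed in $X$. Then $B$ would be a spacelike graph over all of $X$, and so a CMC Cauchy hypersurface. By Proposition \ref{prop:cmc}-ii) this would give $H_*\in I$, which is impossible because $I$ is open.
\end{proof}

\section{Construction of the vacuum spacetimes}\label{sec:data}

If $\Scal_g=-6$, then $(g,g)$ solves \eqref{eq:constraints} and has mean curvature $3$. We look for such metrics on $X_1\#X_2\cong X$, where $X_1=X$ and $X_2=S^3$.

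Each $X_i$ carries a metric of negative total scalar curvature \cite[Chapter 4]{Be}. We make it flat near a point $p_i$ by a cutoff in normal coordinates. On a ball of small radius this is a uniformly $C^2$ bounded change, so the total scalar curvature stays negative. The resulting conformal class contains a metric $g_i$ with $\Scal_{g_i}=-6$. Thus, for some $\ell>0$, there are coordinates $x$ and $y$, centred at $p_1$ and $p_2$, in which
\[
g_1=U_1(x)^4|dx|^2\ \ (|x|\leq2\ell),\qquad g_2=U_2(y)^4|dy|^2\ \ (|y|\leq2\ell),\qquad U_i(0)=1,\quad \tfrac34\leq U_i\leq2 .
\]
For small $m>0$ we remove the closed coordinate balls of radius $m^2/(8\ell)$ and identify the remaining open coordinate annuli by
\[
y=\frac{m^2}{4}\frac{x}{|x|^2}.
\]
The resulting manifold $X_m$ is diffeomorphic to $X$. On the annulus $g_2=V^4|dx|^2$, where $V:=\frac m{2|x|}U_2(y)$. Let $\chi$ be a radial cutoff function with $0\leq\chi\leq1$, equal to $1$ on the ball of radius $\ell/2$ and to $0$ outside the ball of radius $\ell$. The formula
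\[
\bar g:=\bar U^4|dx|^2,\qquad\bar U:=\chi(y)U_1(x)+\chi(x)V,
\]
defines a metric that extends by $g_1$ and $g_2$ to $X_m$. The construction is symmetric in $(X_1,x)$ and $(X_2,y)$.

\begin{lemma}\label{lem:gluing}
For small $m$ there is a smooth positive function $\phi_m$ on $X_m$ such that $g_m:=\phi_m^4\bar g$ has scalar curvature $-6$. As $m\to0$ we have $\sup_{X_m}|\phi_m-1|\to0$, and $g_m\to g_i$ in $C^\infty_{\rm loc}(X_i\setminus\{p_i\})$.
\end{lemma}

\begin{proof}
Both $U_1$ and $V$ solve the Euclidean equation $\Delta U=\frac34U^5$. Where both cutoffs equal $1$ we therefore have
\[
\Scal_{\bar g}=-6\,\frac{U_1^5+V^5}{(U_1+V)^5}\in\Big[-6,-\frac38\Big],
\]
and elsewhere $\Scal_{\bar g}=-6+O(m)$. So the constants $1/2$ and $2$ are a subsolution and a supersolution of
\[
8\Delta_{\bar g}\phi=\Scal_{\bar g}\phi+6\phi^5 .
\]
There is thus a smooth solution $\phi_m$ with $1/2\leq\phi_m\leq2$, and $\Scal_{g_m}=-6$.

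By elliptic estimates, $\phi_m$ subconverges in $C^\infty_{\rm loc}(X_i\setminus\{p_i\})$ to a solution of $8\Delta_{g_i}\phi=6(\phi^5-\phi)$ with values in $[1/2,2]$. The singularity at $p_i$ is removable, and the maximum principle gives $\phi\equiv1$. Hence $\phi_m\to1$ in $C^\infty_{\rm loc}(X_i\setminus\{p_i\})$.

It remains to consider the neck $A_\eta:=\{|x|\leq\eta,\ |y|\leq\eta\}$, with $\eta$ small. There $x\cdot\nabla\bar U\geq-(1+C\eta)\bar U\geq-\frac54\bar U$, so
\[
\Delta_{\bar g}|x|^2=\bar U^{-4}\Big(6+4\,\frac{x\cdot\nabla\bar U}{\bar U}\Big)\geq\bar U^{-4}>0 .
\]
On the half $|x|\geq m/2$ we have $\bar U\leq4$. By symmetry, $\Delta_{\bar g}(|x|^2+|y|^2)\geq4^{-4}$ on all of $A_\eta$. As $|\Delta_{\bar g}\phi_m|\leq C$, the maximum principle gives
\[
\sup_{A_\eta}|\phi_m-1|\leq\sup_{\partial A_\eta}|\phi_m-1|+C\eta^2 .
\]
We conclude by letting first $m\to0$ and then $\eta\to0$.
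\end{proof}

Let $(M_m,\g_m)$ be the development of $(g_m,g_m)$, and let $\hat M_m:=(M_m,m^{-2}\g_m)$. The data of $\hat M_m$ are $(\hat g,m\hat g)$, with $\hat g=m^{-2}g_m$. In the coordinate $z=x/m$,
\begin{equation}\label{eq:U}
\hat g=U^4|dz|^2,\qquad U(z):=(\phi_m\bar U)(mz),\qquad\Delta U=\tfrac34m^2U^5 .
\end{equation}
By Lemma \ref{lem:gluing}, $U\to1+\frac1{2|z|}$ locally uniformly on $\Sigma=\R^3\setminus\{0\}$, and by \eqref{eq:U} the convergence is smooth. So the data of $\hat M_m$ converge to \eqref{eq:schdata}, and Proposition \ref{prop:stability} applies. The normal exponential maps of the initial hypersurfaces then converge as well. We may therefore use them as the embeddings, and we obtain the following.

\begin{lemma}\label{lem:convergence}
On every relatively compact open subset of $\Sch$, the Gaussian coordinates $(t,z)$ of $\hat M_m$ define, for small $m$, an embedding into $\hat M_m$. In these coordinates $m^{-2}\g_m$ converges smoothly to the Schwarzschild metric.
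\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $z_0\in\Sigma$ and consider the timelike segment
\[
\sigma:=\{(t,z_0):-1\leq t\leq t_{1/4}(z_0)\}\subset\Sch .
\]
Its future endpoint is screened by Proposition \ref{prop:sch}, and the Kretschmann scalar $48r^{-6}$ is positive on it. By Lemmas \ref{lem:stable} and \ref{lem:convergence} we can fix $m$ so small that the image of $\sigma$ in $M_m$ has the same two properties; note that both are invariant under scaling of the metric.

The initial hypersurface of $M_m$ is the leaf $S_3$. By Lemma \ref{lem:nomax} and Proposition \ref{prop:cmc}-ii), for small $\delta>0$ the leaves $S':=S_{3+\delta}$ and $S'':=S_{3-\delta}$ exist, and $\sigma$ crosses $S'$.

Now let $M$ be the development of vacuum data close to $(g_m,g_m)$. By Proposition \ref{prop:stability} and Lemma \ref{lem:stable}, there is an open neighbourhood $\mathcal U$ of $(g_m,g_m)$ for whose elements the whole configuration persists. That is, $M$ contains Cauchy hypersurfaces $S'$ and $S''$, the second in the future of the first, with $H_{S'}>3>H_{S''}$. It also contains a compact timelike segment $\sigma$ which starts in the past of $S'$, ends at a screened point, and has positive Kretschmann scalar along it.

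Proposition \ref{prop:cmc}-i) gives i). By Lemma \ref{lem:nomax} and Proposition \ref{prop:cmc}-ii), every CMC Cauchy hypersurface of $M$ has $H>0$. So Theorem \ref{thm:barrier} gives ii), the open set being that of the screened points. Finally, a leaf $S_h$ with $h\leq3$ has the first endpoint of $\sigma$ in its past and the second in its future. It therefore meets $\sigma$, which proves iii).
\end{proof}

\section{The small mass limit of the CMC foliation}\label{sec:limit}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
We take the data of Section \ref{sec:data} and work in $\hat M_m$. From now on the leaves are labelled by their mean curvature in $\hat M_m$, which ranges over $\hat I:=mI$. The initial leaf has $h=3m$, and the leaf in i) corresponds to
\[
h_T:=3m-3m^2T .
\]
For $h\in\hat I$ with $h\leq3m$, let $u_h:X_m\to[0,\infty)$ be the time at which the normal geodesic from a point of $X_m$ meets the leaf. By transversality $u_h$ is smooth and depends continuously on $h$, and $u_{3m}=0$. Every point of the leaf is obtained in this way, since it is joined to $X_m$ by a maximizing geodesic.\\

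\textbf{Step 1:} \emph{let $Q\subset\Sigma$ be compact and $0<c<3/2$. For small $m$ we have $u_h<t_c$ on $Q$ for all $h$.}\\

By Proposition \ref{prop:sch} and Lemmas \ref{lem:stable} and \ref{lem:convergence}, any compact subset of $\{r<1/2\}$ in the black hole is screened in $\hat M_m$ for small $m$. For $c<1/2$ the claim thus follows from Theorem \ref{thm:barrier}.

Let $1/2\leq c<3/2$. By continuity in $h$, it suffices to show that no leaf meets the graph of $t_c$ over $Q$. Fix $c'\in(c,3/2)$. In the black hole region set $F:=r+\varepsilon\bar t^{\,2}$ and $W:=\{r\geq1/4,\ F\leq c'\}$. The set $W$ is compact, and $|\varepsilon\bar t|\leq\sqrt{2\varepsilon}$ on it. Hence, for small $\varepsilon$, the level sets of $F$ in $W$ are spacelike and their mean curvature differs from \eqref{eq:cyl} by $O(\sqrt\varepsilon)$. We fix $\varepsilon>0$ so small that this mean curvature is negative on $W$, and that $F<c'$ on the graph of $t_c$ over $Q$.

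For small $m$ these level sets have negative mean curvature in $\hat M_m$ too, and no leaf meets $W\cap\{r=1/4\}$. If a leaf met the graph of $t_c$ over $Q$, the minimum of $F$ on its intersection with $W$ would be attained in the interior of $W$. The leaf would touch a level set of $F$ from the past there. As $h>0$, this contradicts Lemma \ref{lem:compare}-i).\\

\textbf{Step 2:} \emph{on each compact subset of $\Sigma$, the functions $u_h$ are bounded in every $C^k$ norm, uniformly in $h$, as $m\to0$. Any limit $u$ along a sequence $m\to0$ has a spacelike maximal graph over $\Sigma$, and $0\leq u\leq t_{3/2}$.}\\

Let $(\mathsf T,\mathsf X)$ be Kruskal coordinates with $\Sigma=\{\mathsf T=0\}$. The function $\tau:=A-\mathsf T-\frac12\sqrt{1+\mathsf X^2}$ has timelike gradient, and $\{\tau\geq0,\ 0\leq t\leq t_{1/4}\}$ is compact for each $A$. Take a relatively compact open subset of $\Sigma$ containing the projection of this set. By Step 1, for small $m$ the graphs of the $u_h$ over it satisfy the assumptions of Theorem \ref{thm:gradient}, with an exponent $k$ independent of $m$ and $h$. Since $A$ is arbitrary, the tilt is locally uniformly bounded. Elliptic estimates give the bounds, as in the proof of Theorem \ref{thm:boundary}. The properties of $u$ follow from $0<h\leq3m$ and Step 1.\\

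We now fix $T>0$ and construct barriers away from the neck. For $R\geq2$, let $\Omega_R$ be the complement in $X_m$ of $\{|x|<Rm,\ |y|<Rm\}$. It has two components. We describe everything on the one in $X_1$, and make the same definitions with $y$ in place of $x$ on the other. Put $\rho:=|z|$ where $|x|\leq\ell$, and $\rho:=\ell/m$ on the rest of the component. Constants, including those implied by $O(\cdot)$, may depend on $T$, but not on $R$ or $m$. We first take $R$ large and then $m$ small.\\

\textbf{Step 3:} \emph{over $\Omega_R$ and for $0\leq t\leq5T$, the normal exponential map is a local diffeomorphism and pulls the metric back to $-dt^2+\hat g_t$, with $\hat g_t$ uniformly equivalent to $\hat g$. The second fundamental form $K_t$ and the mean curvature $H_t$ of the level sets of $t$ satisfy}
\begin{equation}\label{eq:gauss}
|K_t|\leq C\rho^{-1},\qquad|\nabla K_t|\leq C\rho^{-2},\qquad H_t=3m-3m^2t+O(m^3+\rho^{-4}).
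\end{equation}

Near a point of $\Omega_R$, rescale lengths by the inverse of the value of $\rho$ at that point. In a chart of fixed size the rescaled metric is uniformly positive and bounded in every $C^k$ norm. Where $|x|\leq\ell$ this follows from \eqref{eq:U} and interior estimates, because $2/3\leq U\leq C$ and $m\rho\leq\ell$; elsewhere it follows from Lemma \ref{lem:gluing}. The rescaled second fundamental form is the rescaled metric times a constant not larger than $\ell$.

These local data form a precompact family. By Proposition \ref{prop:stability}, their Gaussian coordinates exist near the centre of the chart for a uniform time $c_0>0$, with uniform bounds. Taking $c_0R\geq5T$ and scaling back, we obtain the first two estimates in \eqref{eq:gauss}. We also obtain $|\mathring K_t|\leq Ct\rho^{-2}$ for the trace free part of $K_t$, since it vanishes at $t=0$. The Raychaudhuri equation becomes
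\[
\partial_tH_t=-\tfrac13H_t^2-|\mathring K_t|^2=-\tfrac13H_t^2+O(\rho^{-4}),\qquad H_0=3m .
\]
Gronwall's lemma gives $H_t=\frac{3m}{1+mt}+O(\rho^{-4})$, and the last estimate in \eqref{eq:gauss} follows.\\

\textbf{Step 4:} \emph{for $R$ large and fixed and $m$ small, there is a smooth function $b$ on $\Omega_R$ with $0\leq b\leq3TR/\rho$ and with $b>T$ on $\partial\Omega_R$, having the following property. If $f=s\pm b$ for a constant $s$, then wherever $0\leq f\leq5T$ the graph of $f$ is spacelike and its mean curvature satisfies}
\begin{equation}\label{eq:barrier}
\pm\big(H[f]-3m+3m^2f\big)\leq o(m^2),
\end{equation}
\emph{uniformly in $s$ and in the point as $m\to0$.}\\

Let $a:=2TR$, which we may assume to be at least $1$, and set
\[
G:=\frac1{|z|U},\qquad b:=a\,\chi(x)\,(G-G^{3/2}),
\]
extended by zero where $|x|\geq\ell$. As $U\geq2/3$, we have $0\leq b\leq3TR/\rho$. On $\partial\Omega_R$ we have $G\to(R+\frac12)^{-1}$, so $b>T$ there for large $R$ and small $m$. Moreover $|\nabla b|\leq Ca\rho^{-2}$ and $|\nabla^2b|\leq Ca\rho^{-3}$. In particular $|\nabla b|\leq C/R$ is small.

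With all quantities computed in $\hat g_t$ and then evaluated at $t=f$, and with $v=\sqrt{1-|\nabla f|^2}$, the mean curvature of the graph is
\[
H[f]=\frac1v\Big(\hat g_t^{ij}+\frac{f^if^j}{v^2}\Big)\Big(\nabla_i\nabla_jf+(K_t)_{ij}-2f_i(K_t)_{jk}f^k\Big).
\]
By \eqref{eq:gauss}, the metrics $\hat g_t$ and $\hat g$ differ by $O(\rho^{-1})$, and their connections by $O(\rho^{-2})$. Using $1\leq a\leq2T\rho$, we deduce that
\begin{equation}\label{eq:Hf}
\big|H[f]-3m+3m^2f\mp\Delta_{\hat g}b\big|\leq C_1(m^3+a\rho^{-4}).
\end{equation}
The function $1/|z|$ is harmonic and $\Scal_{\hat g}=-6m^2$. The covariance of the conformal Laplacian therefore gives $\Delta_{\hat g}G=-\frac34m^2G$. The derivatives of the cutoff are supported where $\rho$ is comparable to $1/m$, so
\[
\Delta_{\hat g}b\leq-\tfrac34\,a\chi\,G^{-1/2}|\nabla G|^2+Cam^2\rho^{-1}.
\]

Where $\rho\geq m^{-2/3}$, it follows that $\Delta_{\hat g}b+C_1a\rho^{-4}\leq Cam^{8/3}$. Consider now $R\leq\rho\leq m^{-2/3}$, where $\chi=1$. By Lemma \ref{lem:gluing}, $|U-1|\leq C/R+o(1)$ for $R/2\leq|z|\leq2m^{-2/3}$. The interior gradient estimate for \eqref{eq:U} then gives $|z||\partial U|\leq U/2$ in the range considered, and hence $|\nabla G|\geq c\rho^{-2}$. Thus
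\[
\Delta_{\hat g}b+C_1a\rho^{-4}\leq a\rho^{-7/2}\big(-c+C_1R^{-1/2}+Cm^{1/3}\big)<0
\]
for large $R$ and small $m$. Together with \eqref{eq:Hf}, these two bounds prove \eqref{eq:barrier}.\\

We fix $R$ as in Step 4 and so large that $e_{3T/2}<2T$ on $\partial\Omega_R=\{|z|=R\}\cup\{|z|=\frac1{4R}\}$. For $0<\delta\leq T/2$ we put $f^\pm:=T\pm(\delta+b)$.\\

\textbf{Step 5:} \emph{for small $m$ we have $h_T\in\hat I$ and $f^-\leq u_{h_T}\leq f^+$ on $\Omega_R$.}\\

Since $T+\delta\leq f^+\leq5T$, \eqref{eq:barrier} gives $H[f^+]<h_T$ for small $m$. We claim that, for small $m$,
\begin{equation}\label{eq:upper}
u_h<f^+\quad\text{on }\Omega_R,\qquad\text{for all }h\in\hat I\cap[h_T,3m].
\end{equation}
Suppose this fails along a sequence $m\to0$, and for each $m$ take the largest $h$ for which it fails. Then $u_h\leq f^+$ on $\Omega_R$, with equality at some point. By Lemma \ref{lem:compare}-i) this point lies on $\partial\Omega_R$, where $f^+>2T$. Let $u$ be a limit given by Step 2. Then $u\geq2T$ at some point of $\partial\Omega_R$. On the other hand, $\limsup u\leq T+\delta$ at both ends, because $b\leq3TR/\rho$. Lemma \ref{lem:kruskal} gives $u\leq e_{3T/2}<2T$ on $\partial\Omega_R$. This contradiction proves \eqref{eq:upper}.

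By \eqref{eq:upper} and Step 3 on $\Omega_R$, and by Step 1 on its complement, the leaves with $h\in\hat I\cap[h_T,3m]$ lie in a compact subset of $\hat M_m$. If $h_T\notin\hat I$, these would be all the leaves in the future of $X_m$. Then $B$ would be nonempty and compact, against Theorem \ref{thm:boundary}. Hence $h_T\in\hat I$.

Finally, suppose that $s:=\max_{\Omega_R}(f^--u_{h_T})>0$. As $f^-<0$ on $\partial\Omega_R$, the maximum is attained at an interior point. There the graph of $f^--s$ touches the leaf from the past, and $0\leq f^--s\leq T-\delta$. For small $m$, \eqref{eq:barrier} gives $H[f^--s]>h_T$ at this point, which contradicts Lemma \ref{lem:compare}-i).\\

\textbf{Conclusion:} let $u$ be any limit of $u_{h_T}$ as $m\to0$. By Steps 2 and 5 and Lemma \ref{lem:kruskal}, $e_{T-\delta}\leq u\leq e_{T+\delta}$ for every small $\delta>0$. So $u=e_T$, and i) is proved.

Let $Q\subset\Sigma$ be compact and $u_*:=\sup_hu_h$. For small $m$, Step 1 shows that the graph of $u_*$ over $Q$ lies in $B$. It is all of $B$ over $Q$ in these coordinates, because $B$ is achronal. For every $T>0$ and $c<3/2$, i) and Step 1 give
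\[
e_T-o(1)\leq u_*\leq t_c\qquad\text{on }Q,\text{ as }m\to0 .
\]
Letting $T\to\infty$ and $c\uparrow3/2$, we find that $u_*\to t_{3/2}$ uniformly on $Q$. The bounds of Step 2 pass to $u_*$, so the convergence is smooth. This proves ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{And} M.~T. Anderson, \emph{On long-time evolution in general relativity and geometrization of 3-manifolds}, Comm. Math. Phys. 222 (2001), 533--567.

\bibitem{An} L. Andersson, \emph{The global existence problem in general relativity}, in: The Einstein Equations and the Large Scale Behavior of Gravitational Fields, Birkh\"auser, 2004, 71--120; arXiv:gr-qc/9911032.

\bibitem{AM} L. Andersson, V. Moncrief, \emph{Future complete vacuum spacetimes}, in: The Einstein Equations and the Large Scale Behavior of Gravitational Fields, Birkh\"auser, 2004, 299--330.

\bibitem{AMT} L. Andersson, V. Moncrief, A.~J. Tromba, \emph{On the global evolution problem in $2+1$ gravity}, J. Geom. Phys. 23 (1997), 191--205.

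\bibitem{Ba1} R. Bartnik, \emph{Existence of maximal surfaces in asymptotically flat spacetimes}, Comm. Math. Phys. 94 (1984), 155--175.

\bibitem{Ba2} R. Bartnik, \emph{Regularity of variational maximal surfaces}, Acta Math. 161 (1988), 145--181.

\bibitem{Ba3} R. Bartnik, \emph{Remarks on cosmological spacetimes and constant mean curvature surfaces}, Comm. Math. Phys. 117 (1988), 615--624.

\bibitem{BS} R. Bartnik, L. Simon, \emph{Spacelike hypersurfaces with prescribed boundary values and mean curvature}, Comm. Math. Phys. 87 (1982), 131--152.

\bibitem{BO} R. Beig, N. \'O Murchadha, \emph{Late time behavior of the maximal slicing of the Schwarzschild black hole}, Phys. Rev. D 57 (1998), 4728--4737.

\bibitem{BeS} A.~N. Bernal, M. S\'anchez, \emph{Smoothness of time functions and the metric splitting of globally hyperbolic spacetimes}, Comm. Math. Phys. 257 (2005), 43--50.

\bibitem{Be} A.~L. Besse, \emph{Einstein Manifolds}, Springer, 1987.

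\bibitem{BI} D. Bonheure, A. Iacopetti, \emph{A sharp gradient estimate and $W^{2,q}$ regularity for the prescribed mean curvature equation in the Lorentz-Minkowski space}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem{BF} D. Brill, F. Flaherty, \emph{Isolated maximal surfaces in spacetime}, Comm. Math. Phys. 50 (1976), 157--165.

\bibitem{BP} M. Burkhart, D. Pollack, \emph{Causal geodesic incompleteness of spacetimes arising from IMP gluing}, Gen. Relativity Gravitation 51 (2019).

\bibitem{CIP} P.~T. Chru\'sciel, J. Isenberg, D. Pollack, \emph{Initial data engineering}, Comm. Math. Phys. 257 (2005), 29--42.

\bibitem{ES} D.~M. Eardley, L. Smarr, \emph{Time functions in numerical relativity: marginally bound dust collapse}, Phys. Rev. D 19 (1979), 2239--2259.

\bibitem{EW} F. Estabrook, H. Wahlquist, S. Christensen, B. DeWitt, L. Smarr, E. Tsiang, \emph{Maximally slicing a black hole}, Phys. Rev. D 7 (1973), 2814--2817.

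\bibitem{Ge} C. Gerhardt, \emph{$H$-surfaces in Lorentzian manifolds}, Comm. Math. Phys. 89 (1983), 523--553.

\bibitem{GT} D. Gilbarg, N.~S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GL} M. Gromov, H.~B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).

\bibitem{HE} S.~W. Hawking, G.~F.~R. Ellis, \emph{The Large Scale Structure of Space-Time}, Cambridge University Press, 1973.

\bibitem{IMP} J. Isenberg, R. Mazzeo, D. Pollack, \emph{Gluing and wormholes for the Einstein constraint equations}, Comm. Math. Phys. 231 (2002), 529--568.

\bibitem{IM} J. Isenberg, V. Moncrief, \emph{The existence of constant mean curvature foliations of Gowdy 3-torus spacetimes}, Comm. Math. Phys. 86 (1982), 485--493.

\bibitem{IR} J. Isenberg, A.~D. Rendall, \emph{Cosmological spacetimes not covered by a constant mean curvature slicing}, Classical Quantum Gravity 15 (1998), 3679--3688; arXiv:gr-qc/9710053.

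\bibitem{Jo} D. Joyce, \emph{Constant scalar curvature metrics on connected sums}, Int. J. Math. Math. Sci. (2003), 405--450.

\bibitem{Lo} J. Lott, \emph{Collapsing in the Einstein flow}, Ann. Henri Poincar\'e 19 (2018), 2245--2296.

\bibitem{MT} J.~E. Marsden, F.~J. Tipler, \emph{Maximal hypersurfaces and foliations of constant mean curvature in general relativity}, Phys. Rep. 66 (1980), 109--139.

\bibitem{MTW} C.~W. Misner, K.~S. Thorne, J.~A. Wheeler, \emph{Gravitation}, Freeman, 1973.

\bibitem{Rh} B.~L. Reinhart, \emph{Maximal foliations of extended Schwarzschild space}, J. Math. Phys. 14 (1973), 719.

\bibitem{Re} A.~D. Rendall, \emph{Constant mean curvature foliations in cosmological spacetimes}, Helv. Phys. Acta 69 (1996), 490--500; arXiv:gr-qc/9606049.

\bibitem{Ri} H. Ringstr\"om, \emph{The Cauchy Problem in General Relativity}, European Mathematical Society, 2009.

\end{thebibliography}

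\end{document}
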